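\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\defn}{\null\hfill$\lrcorner$}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sZ}{{}^*\Z}
\newcommand{\sO}{{}^*\OO}
\newcommand{\ol}{\overline}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title{Spinors and the Integer Points of Rational Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

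\begin{abstract}
Euler's formulae give every solution of $x^3+y^3+z^3+w^3=0$, but only up to a rational factor. We show that the integer solutions are exactly the values, at integer arguments, of finitely many polynomial maps with integer coefficients. The same holds for every smooth projective surface that is rational over $\Q$, and for every equation $y_1\cdots y_r=F(x)$. The latter class contains the two smallest equations for which Grechuk lists the question as open.

These results follow from a purity theorem: the integral points of the complement of any subset of codimension two in affine space are covered by finitely many polynomial maps. To prove it we encode a point, in any dimension, as a two-component spinor with entries in a larger algebra.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}
\subsection{Background}
A subset of $\Z^n$ is a \textit{polynomial family} if it is the image of some $\Z^N$ under a polynomial map with integer coefficients. The Pythagorean triples are the union of two such families. Which other Diophantine equations can be solved in this way?

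A rational parametrisation does not settle the matter. The classical example is
\begin{equation}\label{eq:euler}
x^3+y^3+z^3+w^3=0.
\end{equation}
Euler found four cubic forms whose values give the rational solutions up to proportion, but to reach a given integer solution one has to divide out a common factor. Hardy and Wright \cite[pp.~199--200]{HW} point out that the problem in integers is a separate one, and leave it unsolved. Choudhry \cite{Ch} gave a complete solution in integers, whose formulae again involve division by a common factor; see also Gar-El and Vaserstein \cite{GV}. To our knowledge it has remained open whether finitely many polynomial formulae can do without the division.

The main positive results come from arithmetic groups. Building on Carter and Keller \cite{CK}, Vaserstein \cite{V} proved that $SL(2,\Z)$ is a polynomial family, and deduced parametrisations for many equations. Larsen and Nguyen \cite{LN} extended his theorem to all rings of integers, and Nguyen \cite{N} to global function fields. Frisch and Vaserstein \cite{FV} treated Pythagorean quadruples, quintuples and sextuples. Grechuk \cite{G} poses the question for all equations in order of size. His list records recent solutions for $x^2+y^2+zt\pm1=0$, $x^2y+zt+1=0$ and $x^2y+z^2\pm1=0$, and gives
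\begin{equation}\label{eq:grechuk}
xyz+t^2+1=0,\qquad x^3+yz+1=0
\end{equation}
as the smallest open cases.

Our approach has a formal parallel in the spinor-horosphere correspondence of Mathews \cite{M}, as extended to every dimension by Zymaris \cite{Z}. In \cite{Z} a spinor always has two components, and the extra dimensions are absorbed by the algebra from which its entries are drawn. The action of $SL(2)$, the parabolic translations, the bracket and the Ptolemy relation all remain available.

Our treatment of coprimality is similar. If $F$ is monic, the condition that $F(x)$ and $y$ be coprime says that $(T-x,y)$ is a unimodular spinor over the algebra of polynomials in $T$ modulo $F$. Any further variables are absorbed by the coefficients of $F$. Parabolic translations let us parametrise all unimodular spinors over such algebras. Brackets and the Ptolemy relation then lead from these spinors back to pairs $(x,y)$.\footnote{Our algebras are commutative, unlike the Clifford algebras of \cite{Z}, and in this case the identities themselves are classical.}

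\subsection{Key Results}
Our first result applies in particular to Euler's equation.
\begin{theorem*}[Rational Surfaces]
Let $X\subset\PP^n$ be a smooth projective surface over $\Q$ which is birational to $\PP^2$ over $\Q$. The integer solutions of the homogeneous equations of $X$ form a finite union of polynomial families, and so do the primitive integer solutions. In particular, this holds for \eqref{eq:euler}.
\end{theorem*}
\noindent The next result settles both equations \eqref{eq:grechuk}.
\begin{theorem*}[Product Equations]
For every $F\in\Z[x]$ and $r\geq1$, the integer solutions of $y_1\cdots y_r=F(x)$ form a finite union of polynomial families.
\end{theorem*}
\noindent Both are deduced in Section \ref{sec:app} from Theorem \ref{thm:purity}, on the complement of a subset of codimension two in affine space. In terms of equations, it reads as follows.
\begin{theorem*}[Coprime Values]
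Let $F_1,\dots,F_r\in\Z[x_1,\dots,x_n]$ have no non-constant common factor, and let $c$ be a non-zero integer. The integer solutions of
\[z_1F_1(x)+\dots+z_rF_r(x)=c\]
form a finite union of polynomial families.
\end{theorem*}
\noindent The equation of $SL(2,\Z)$ is the case $z_1x_1+z_2x_2=1$. Our proofs use a compactness argument, so they give neither explicit formulae nor a bound on the number of families.

\section{Ultrapowers, Lifts, and General Position}
Varieties and morphisms are over $\Q$ unless we say otherwise. The empty set has infinite codimension.

\subsection{Lifting Points}
An ultrapower saves us from counting parameters.\footnote{Compare the account by Morris \cite{Mo} of the work of Carter, Keller and Paige.} Fix a non-principal ultrafilter on $\mathbb N$, and let $\sZ$ be the corresponding ring of classes of integer sequences. Classes of constant sequences are called \textit{ordinary}. To argue \textit{termwise} is to apply a statement to almost every term of a sequence.

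Put $R=\sZ\otimes\Q$, so that only ordinary denominators are allowed. A divisor of a non-zero ordinary integer is ordinary, so $R^\times=\Q^\times$. Since a non-zero polynomial has finitely many roots, $\Q$ is algebraically closed in $\Frac R$. For each number field $K$, the ring $R_K=R\otimes K$ is a B\'ezout domain. Indeed, by finiteness of the class number, a finitely generated ideal of the ultrapower of $\OO_K$ becomes principal on multiplication by a fixed non-zero ideal of $\OO_K$, and the latter generates $R_K$.

\begin{definition}[Lifts]
Let $A$ be the polynomial ring over $\Q$ with one variable $Y_r$ for each $r\in R$, and let $A\to R$, $a\mapsto\ol a$, send $Y_r$ to $r$. A point of $X(R)$ {\normalfont lifts} if it comes from $X(A)$. Equivalently, it is $\varphi(t)$ for some morphism $\varphi:\A^N\to X$ and some $t\in R^N$. We call $X$ {\normalfont parametrisable} if every point of $X(R)$ lifts.\defn
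\end{definition}

\begin{lemma}\label{lem:compact}
Let $X\subset\A^n$ be locally closed and let $S\subset X(\Q)\cap\Z^n$. Suppose that the class of every sequence in $S$ is a point of $X(R)$ which lifts. Then $S$ is covered by finitely many sets $\varphi(\Z^N)$, where $\varphi:\A^N\to X$ has integer coefficients.
\end{lemma}
\begin{proof}
Enumerate the morphisms $\varphi_j:\A^{N_j}\to X$. Suppose that for each $i$ some $s_i\in S$ lies outside the first $i$ sets $\varphi_j(\Z^{N_j})$. The class of $(s_i)$ is some $\varphi_j(t)$, and after rescaling the variables $t$ has entries in $\sZ$. Then $s_i\in\varphi_j(\Z^{N_j})$ for infinitely many $i$, a contradiction.

So finitely many morphisms $\varphi$ suffice. If $D$ is a common denominator of the coefficients of $\varphi$, integrality of $\varphi(t)$ depends only on $t$ modulo $D$. For each residue $t_0$ with $\varphi(t_0)$ integral, $\varphi(t_0+Dt)$ has integer coefficients.
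\end{proof}

\subsection{Avoiding Closed Sets}
A point of $R^m$ \textit{avoids} a closed set if the values of the equations of that set generate the unit ideal of $R$; that is, if it is an $R$-point of the complement. The following is a form of a well-known fact about coprime values of polynomials (see \cite{BD}).

\begin{lemma}\label{lem:avoid}
Let $W\subset\A^m_R$ be defined by finitely many equations, and contain no fibre of $\A^m_R\to\Spec R$.
\begin{enumerate}[label=\roman*)]
\item For each non-zero $c\in R$, some point of $R^m$ avoids $W\cap\{c=0\}$.
\item If the generic fibre of $W$ has codimension at least two, some point of $R^m$ avoids $W$.
\end{enumerate}
\end{lemma}
\begin{proof}
For i), clear the denominators of $c$ and of the equations $h_j$. The coefficients of the $h_j$ generate $R$. By interpolation, their values on a finite grid in $\Z^m$ generate an ideal of $\sZ$ containing an ordinary integer $D>0$. Now argue termwise. For each prime $p\mid c$ there is a grid point $a_p$ with $v_p(h_j(a_p))\leq v_p(D)$ for some $j$. Choose $a\equiv a_p$ modulo $p^{v_p(D)+1}$ for all these $p$. The greatest common divisor of $c$ and the $h_j(a)$ then divides $D$.

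For ii), choose $a_0\in R^m$ at which some equation has a value $c\neq0$. By i), some $a_1$ avoids $W\cap\{c=0\}$, and so does every point of the Zariski dense set $a_1+c\Z^m$. We may therefore assume that the line $s\mapsto a_0+s(a_1-a_0)$ misses the generic fibre of $W$. The preimage of $W$ in $\A^1_R$ then lies in $\{c'=0\}$ for some $c'\ne0$. It contains no fibre, as it omits $s=0$ where $c\neq0$ and $s=1$ where $c=0$. Apply i) again.
\end{proof}

\begin{definition}
Let $\omega\in\sZ$ be the class of the sequence $(i!)$. An element of $R$ is {\normalfont rough} if it generates the unit ideal of $R$ together with $\omega$.\defn
\end{definition}
\noindent A rough element is non-zero, and its valuation at each ordinary prime is ordinary.

The next lemma uses the shears of Gromov \cite{Gr} and Winkelmann \cite{W}.
\begin{lemma}[General Position]\label{lem:move}
Let $Z,\Sigma\subset\A^n$ be closed of codimension at least two, let $U=\A^n\setminus Z$, and let $h$ be a non-zero polynomial. For each $u\in U(R)$ there is $u'\in U(R)$ avoiding $\Sigma$, with $h(u')$ rough, such that $u$ lifts to $U$ if $u'$ does.
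\end{lemma}
\begin{proof}
A \textit{shear} is a map $u\mapsto u+ag(u)e$, where $a$ is a parameter, $e\in\Q^n$, and the polynomial $g$ vanishes on $Z$ and is constant in the direction $e$. It is an automorphism of $U$, inverted by changing the sign of $a$. So shears with $a\in R$ do not affect whether a point lifts.

Let $p$ be a geometric point of $U$. For general $e$, the projective line through $p$ in the direction $e$ misses the projective closure of $Z$. Projection along $e$ then maps $Z$ to a closed set not containing the image of $p$, so we can choose $g$ with $g(p)\neq0$. By quasi-compactness, finitely many vector fields $ge$ span every tangent space of $U$.

Let $\tau:U\times\A^m\to U$ be the composite of the corresponding shears. Each $\tau(p,\cdot)$ is smooth at $0$. The map $\tau_p(a,a')=\tau(\tau(p,a),a')$ is smooth if $\tau(p,\cdot)$ is smooth at $a$, or if $\tau(\tau(p,a),\cdot)$ is smooth at $a'$. Hence it is smooth outside codimension two. It follows that $\tau_p^{-1}(\Sigma)$ has codimension at least two and that $h\circ\tau_p\neq0$. Apply Lemma \ref{lem:avoid} ii) to $\tau_u^{-1}(\Sigma)\cup\{\omega=h\circ\tau_u=0\}$.
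\end{proof}

\section{Spinors, Parabolic Translations, and Special Linear Groups}
\subsection{Two-Component Spinors}
We use the notation of \cite{Z}.
\begin{definition}[Spinors]
A {\normalfont spinor} over a commutative ring is a pair $\kappa=(\xi,\eta)$, regarded as a column. It is {\normalfont unimodular} if its entries generate the unit ideal. The {\normalfont bracket} and the {\normalfont parabolic translations} are
\[\{\kappa_1,\kappa_2\}=\xi_1\eta_2-\eta_1\xi_2,\qquad
P^\kappa_v=\mat{1-v\xi\eta}{v\xi^2}{-v\eta^2}{1+v\xi\eta}.\tag*{$\lrcorner$}\]
\end{definition}
\noindent Thus $P^\kappa_v\psi=\psi+v\{\kappa,\psi\}\kappa$, and $P_v^{M\kappa}=MP_v^\kappa M^{-1}$ when $\det M=1$. The matrix $P^\kappa_v$ has determinant one whether or not $\kappa$ is unimodular, so the entries of $\kappa$ can serve as free parameters. Any three spinors satisfy
\begin{equation}\label{eq:ptolemy}
\{\kappa_2,\kappa_1\}\psi=\{\kappa_2,\psi\}\kappa_1-\{\kappa_1,\psi\}\kappa_2,
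\end{equation}
which becomes the Ptolemy relation on taking the bracket with a fourth.

The aim of this section is the following theorem.
\begin{theorem}\label{thm:spinor}
Let $F\in A[T]$ be monic of degree $d\geq1$, and suppose that the discriminant of $\ol F$ is rough. Then $SL(2,A[T]/(F))\to SL(2,R[T]/(\ol F))$ is surjective.
\end{theorem}
\noindent The proof follows the method of \cite{CK}, \cite{V} and \cite{LN}. We give it in full because we need it uniformly for varying orders, which need not be maximal or even domains.

Write $B=R[T]/(\ol F)$. After rescaling $T$, we may represent $\ol F$ by monic polynomials $F_i\in\Z[T]$ whose discriminants have bounded $2$-adic valuation. Let $\OO_i$ be the order which is maximal at $2$ and agrees with $\Z[T]/(F_i)$ at odd primes. The index of $\Z[T]/(F_i)$ in $\OO_i$ is bounded. Hence $B=\sO\otimes\Q$, where $\sO$ is the ultraproduct of the $\OO_i$.

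Let $H\subset SL(2,B)$ be the image of the map in the theorem. It is a subgroup, it is closed under transposition, and it contains the elementary matrices. A matrix lies in $H$ exactly when its first row, or equally its first column, lifts to a unimodular spinor over $A[T]/(F)$. For unimodular spinors over $B$, write $\kappa\sim\kappa'$ if both lift or neither does. This is so when $\kappa'$ arises from $\kappa$ by swapping the entries, scaling one by an element of $\Q^\times$, or adding a multiple of one to the other.

\subsection{Choosing Primes}
We use Artin reciprocity for ray class fields, and the following form of Chebotarev's theorem. Each element of the Galois group of an abelian extension of number fields is the Frobenius of infinitely many primes of absolute degree one.\footnote{Ramification is used in the same way in \cite{N}, for $k=2$, to make two conditions on a prime compatible.}

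\begin{lemma}\label{lem:primes}
Let $\OO$ be an order of index $\iota$ in the maximal order $\OO_{\max}$ of a product of number fields $K_j$. Let $\mathfrak m\subset\OO$ be an ideal of finite index, and let $b\in\OO$ be prime to $\mathfrak m$.
\begin{enumerate}[label=\roman*)]
\item There is $b'\equiv b\pmod{\mathfrak m}$ whose components have as norms arbitrarily large primes $p_j$, and $\OO/(b')\cong\prod\mathbb F_{p_j}$.
\item Let $k\geq1$ and $a\in\OO$. Suppose that in each $K_j$ the element $a$ has valuation one at some prime not dividing $\mathfrak f=\iota\mathfrak m\OO_{\max}$. Then we may also require $a$ to be a $k$th power modulo $b'$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\mathfrak f\subset\mathfrak m$. Units lift along surjections of finite rings, so we may assume that $b$ is prime to $\mathfrak f$, and also totally positive. Work in one field $K=K_j$. Let $K'$ be the ray class field for $\mathfrak f$ and all real places. Put $L=K$ in case i), and $L=K(a^{1/k})$ in case ii). In the second case $L$ is totally ramified at a prime where $K'$ is unramified. So in both cases $L\cap K'=K$.

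By Chebotarev's theorem for $LK'/L$, infinitely many primes of $L$ of absolute degree one lie over primes $\mathfrak p$ in the ray class of $(b)$. Such a $\mathfrak p$ has prime norm and a totally positive generator congruent to $b$ modulo $\mathfrak f$. In case ii), $a$ is a $k$th power modulo $\mathfrak p$. Take these generators as the components of $b'$. Then $b'$ lies in $\OO$ and is prime to $\iota$, so $\OO/(b')=\OO_{\max}/(b')$.
\end{proof}

\subsection{Relations Between Spinors}
Part i) below is due to Vaserstein. Parts ii) and iii) adapt results of \cite{V} and \cite{LN}.
\begin{lemma}\label{lem:relations}
\leavevmode
\begin{enumerate}[label=\roman*)]
\item If $(a,b)$ is unimodular over $B$ and $a\equiv1\pmod e$, then $(a,be^2)\sim(a,b)$.
\item If $a,b,e\in\sO$ and $(1+ae,b)$ is unimodular over $\sO$, then $(1+ae,be)\sim(1+ae,b)$.
\item Let $\alpha\in SL(2,\sO)$ have first row $(a,b)$, and let $m\in\sZ$ be positive. Then $\alpha^{2m}\in H$ if and only if $(a^{2m},b)$ lifts.
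\end{enumerate}
\end{lemma}
\begin{proof}
For i), given any matrix $M$ with columns $\kappa_1,\kappa_2$, put
\[\Phi(M)=P_1^{\kappa_1}P_1^{\kappa_2}P_1^{\kappa_1}J^{-1},\qquad J=\mat01{-1}0.\]
This has determinant one, and $\Phi(1)=1$. If $\det M=1$, then $\Phi(M)=MJM^{-1}J^{-1}=MM^{\mathsf T}$. Let $D=\operatorname{diag}(e,1)$. Since $\Phi(1+eM_1)\equiv1\pmod e$, the matrix $D\Phi(1+eM_1)D^{-1}$ is polynomial in $e$ and the entries of $M_1$. All its values over $B$ therefore lie in $H$.

Write $a=1+a_1e$. As $(a,be)$ is unimodular, we can solve $a_1+ad_1-bce=0$ for $c$ and $d_1$. For $M_1=\left(\begin{smallmatrix}a_1&b\\c&d_1\end{smallmatrix}\right)$ we have $\det(1+eM_1)=1$, and the value of our polynomial matrix is
\[\mat{a}{be^2}{c}{1+d_1e}\mat{a}{ce^2}{b}{1+d_1e}.\]
This may be checked in the universal ring defined by the one relation, where $e$ is not a zero divisor. So either both factors lie in $H$ or neither does. Compare the first row of the first factor with the first column of the second.

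For ii), the substitutions $b\mapsto b+z(1+ae)$ and $a\mapsto a+zb$ replace both spinors by equivalent ones. Argue termwise. First arrange that $b$ is not a zero divisor, and choose in each $K_j$ a prime not dividing $\iota b$. Next arrange that $a$ has valuation one at these primes, and that $1+ae$ is not a zero divisor. The chosen primes do not divide $1+ae$. By Lemma \ref{lem:primes} ii), we can now change $b$ so that $-a$ is a square modulo $b$, and then change $a$ so that $a=-s^2$. Finally, using i) with $s$ in place of $e$,
\[(1-s^2e,b)\sim(1-s^2e,bes^2)\sim(1-s^2e,be).\]

For iii), write $\alpha^m=f+g\alpha$ with $f,g\in\sO$, by the Cayley--Hamilton theorem, and let $t$ be the trace of $\alpha^m$. Then $\alpha^{2m}=t\alpha^m-1$ has first row $(a',tgb)$ with $a'\equiv-1\pmod t$. Modulo $g$, the matrix $\alpha^m$ is a scalar of square one, so $a'\equiv1\pmod g$. Modulo $b$, the matrix $\alpha$ is triangular, so $a'\equiv a^{2m}\pmod b$. Two applications of ii) give
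\[(a',tgb)\sim(a',tb)\sim(-a',tb)\sim(-a',b)\sim(a^{2m},b).\qedhere\]
\end{proof}

\subsection{Lifting Spinors}
\begin{proof}[Proof of Theorem \ref{thm:spinor}]
Put $k=2\,d!\,(d!+1)!$. For every positive integer $m$ there is an integer $r$ prime to $m$ with
\begin{equation}\label{eq:gcd}
\gcd(m,r^{d!}-1)\mid k.
\end{equation}
Indeed, take $r\equiv5\pmod8$ to be a primitive root modulo $\ell^2$ for each odd prime $\ell\mid m$. Then $v_2(r^{d!}-1)=2+v_2(d!)$. For odd $\ell\mid m$, the valuation is $1+v_\ell(d!)$ if $\ell-1$ divides $d!$, and zero otherwise.

Let $(a,b)$ be unimodular over $B$. We first make it unimodular over $\sO$. The norm $N(b+za)\in R[z]$ is non-zero over every residue field of $R$, so by Lemma \ref{lem:avoid} i) we may assume that $N(b)$ is rough. Scale so that $a,b\in\sO$. They generate an ideal containing an even ordinary integer $D>0$. By roughness $N(b)=n_0n_1$, where $n_0$ divides an ordinary power of $D$ and $n_1\in\sZ$ is prime to $D$.

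Choose $a'\in\sO$ with $a'\equiv a\pmod{n_1}$ and $a'\equiv1\pmod D$. Then $(a',b)\sim(a,b)$, since $n_1\in bB$. A maximal ideal of $\sO$ containing $a'$ and $b$ cannot contain $D$. It would thus contain $n_1$, hence $a$, hence $D$ after all. So $(a',b)$ is unimodular over $\sO$. After swapping and renaming, $(a,b)$ is unimodular over $\sO$ and $b\equiv1\pmod2$.

We next make the first entry a power, arguing termwise. Change $a$ modulo $b$ so that it has valuation one at every prime above $2$. The ideal $\mathfrak m=\OO_i\cap a\OO_i[\frac12]$ has odd index, and $2\mathfrak m\subset a\OO_i$. Lemma \ref{lem:primes} ii) gives $b'\in b+\frac12a\OO_i$, prime to $a$, modulo which $a$ is a $2k$th power. After renaming again, it remains to lift $(a^{2k},b)$, where $(a,b)$ is unimodular over $\sO$ and $b$ is not a zero divisor.

Let $m$ be the order of $(\OO_i/(b))^\times$, and take $r$ as in \eqref{eq:gcd}. Change $a$ modulo $b$ so that it is prime to $m$ and not a zero divisor. Complete the row $(a,b)$ to a matrix $\alpha$ of determinant one, whose lower left entry $c$ is free to vary modulo $a$. By the Chinese remainder theorem and Lemma \ref{lem:primes} i), we may assume that $c\equiv r\pmod m$ and that $\OO_i/(c)\cong\prod\mathbb F_{p_j}$, where the $p_j$ are the norms of the components of $c$. Then $p_j\equiv r^{[K_j:\Q]}\pmod m$.

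Let $m'$ be the least common multiple of the $p_j-1$. By \eqref{eq:gcd}, $\gcd(m,m')$ divides $k$. Write $k=mu-m'u'$ with $u,u'>0$. We have
\[a^{2mu}\equiv1\pmod b,\qquad a^{2m'u'}\equiv1\pmod c.\]
Lemma \ref{lem:relations} iii), applied to $\alpha$ and its transpose, shows that $\alpha^{2mu}$ and $\alpha^{2m'u'}$ lie in $H$. So $\alpha^{2k}\in H$, and the same lemma shows that $(a^{2k},b)$ lifts.
\end{proof}

\begin{corollary}\label{cor:level}
Let $q\in A$ have rough image. Every $\gamma\in SL(2,R)$ with $\gamma\equiv1\pmod{\ol q}$ lifts to a matrix in $SL(2,A)$ congruent to $1$ modulo $q$.
\end{corollary}
\begin{proof}
Take $F=T(T-q)$. Evaluation at $0$ and $\ol q$ identifies $B$ with the ring of pairs in $R^2$ that are congruent modulo $\ol q$. Lift $(\gamma,1)$ to $G(T)$, and take $G(0)G(q)^{-1}$.
\end{proof}
\noindent For principal congruence subgroups of $SL(2,\Z)$, see also \cite{V}.

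\section{From Spinors to Coprime Values}
A lift of the spinor $(T-x,y)$ need not have the same shape. We shall restore the shape by translating the lift, and the translations that fail to do so will form the graph of a rational map. We therefore begin with complements of graphs.

\subsection{The Complement of a Graph}
\begin{proposition}\label{prop:graph}
Let $t$ and $w$ be coordinates on $\A^N$ and $\A^2$, let $v\in\Q[t]^2$, and let $\nu\in\Q[t]$ be non-zero. Let $Z\subset\A^N\times\A^2$ be closed. Suppose that $Z$ is given by $v+\nu w=0$ where $\nu\neq0$, and that $Z\cap\{\nu=0\}$ has codimension at least three. Then the complement $U$ of $Z$ is parametrisable.
\end{proposition}
\begin{proof}
Write $n=N+2$, $u=(t,w)$ and $\rho(u)=v(t)+\nu(t)w$. On $U$, the spinor $\rho$ can vanish only where $\nu$ does. So some power $\nu^k$ lies in the ideal sheaf on $U$ generated by the entries of $\rho$. For $z\in\A^2$, put
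\[\sigma(u,z)=(t,w+\nu(t)^{k+1}z).\]

\textit{Step 1. If $u$ and $u'=\sigma(u,z)$ lie in $U(R)$, $\nu(u)$ is rough, and $u$ lifts, then $u'$ lifts.}

The spinors $\rho(u)$ and $\rho(u')$ are congruent modulo $\nu^{k+2}$, and the entries of each generate an ideal containing $\nu^k$. So they generate the same ideal $gR$, and the unimodular spinors $\rho(u)/g$ and $\rho(u')/g$ are congruent modulo $\nu^2$. Hence $\gamma\rho(u)=\rho(u')$ for some $\gamma\in SL(2,R)$ with $\gamma\equiv1\pmod{\nu^2}$. To see this, change basis so that the first spinor is $(1,0)$, complete the second to a matrix, and clear its upper right entry modulo $\nu^2$ by a column operation.

Let $\tilde u=(\tilde t,\tilde w)\in U(A)$ lift $u$, and put $\tilde\nu=\nu(\tilde t)$. Corollary \ref{cor:level} lifts $\gamma$ to $\tilde\gamma=1+\tilde\nu^2G\in SL(2,A)$. The point
\[\tilde u'=(\tilde t,\ \tilde w+\tilde\nu G\rho(\tilde u))\]
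satisfies $\rho(\tilde u')=\tilde\gamma\rho(\tilde u)$, and so maps to $u'$. At primes of $A$ where $\tilde\nu\neq0$, this identity shows that $\tilde u'$ lies in $U$. At the other primes it agrees with $\tilde u$. Thus $\tilde u'\in U(A)$.

\textit{Step 2. For each $j\leq n$ there is a polynomial $G_j(u,z)$, independent of $u_j$ and vanishing on $\sigma^{-1}(Z)$, whose coefficients as a polynomial in $z$ have no common factor.}

Where $\nu\neq0$, the set $\sigma^{-1}(Z)$ is the graph $z=-\rho(u)/\nu^{k+2}$. It has codimension two, so a non-zero polynomial independent of $u_j$ vanishes on it. The graph is irreducible and dominates $\A^n$, so we may divide this polynomial by its content in $z$. The rest of $\sigma^{-1}(Z)$ is $(Z\cap\{\nu=0\})\times\A^2$. By the codimension hypothesis, two coprime polynomials $h_1(u),h_2(u)$ independent of $u_j$ vanish there. Multiply by $h_1+z_1h_2$ and use Gauss's lemma.

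Let $\Sigma\subset\A^n$ be the union of $Z$ and, for each $j$, the common zero set of the coefficients of $G_j$. It has codimension at least two.

\textit{Step 3. Let $u,u'\in R^n$ avoid $\Sigma$ and differ only in the $j$th coordinate, with $\nu(u)$ and $\nu(u')$ rough. If $u$ lifts, then $u'$ lifts.}

Put $G(z)=G_j(u,z)=G_j(u',z)$. Its coefficients generate $R$. Consider
\[\{z:\sigma(u,z)\in Z\}\cup\{\omega=G(z)=0\}\subset\A^2_R.\]
The first set omits $z=0$, so the union contains no fibre. Its generic fibre is a single point. By Lemma \ref{lem:avoid} ii) there is $z$ with $\sigma(u,z)\in U(R)$ and $G(z)$ rough. In the same way there is $z'$ with $\sigma(u',z')\in U(R)$ and $G(z')$ coprime to $\omega G(z)$. Write
\[u_j'-u_j=a\omega G(z)+a'G(z'),\qquad u''=u+a\omega G(z)e_j,\]
where $e_j$ is the $j$th basis vector. As $u''\equiv u\pmod\omega$, the element $\nu(u'')$ is rough. Now follow the chain
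\[u,\quad\sigma(u,z),\quad\sigma(u'',z),\quad\sigma(u'',z'),\quad\sigma(u',z'),\quad u'.\]
The second and fourth moves are induced by shears $(u,z)\mapsto(u+bG_j(u,z)e_j,z)$. These are automorphisms of $\sigma^{-1}(U)$, which $(\sigma,z)$ identifies with $U\times\A^2$. So all six points lie in $U(R)$, and these two moves preserve the existence of a lift. Step 1 covers the other three.

\textit{Step 4.} For $c\in\Q^n$ and $0\leq j\leq n$, put $\pi_j(u)=(u_1,\dots,u_j,c_{j+1},\dots,c_n)$. For general $c$ we have $\nu(c)\neq0$, and each $\pi_j^{-1}(\Sigma)$ has codimension at least two. Let $u\in U(R)$. By Lemma \ref{lem:move}, we may assume that all the $\pi_j(u)$ avoid $\Sigma$ and that all the $\nu(\pi_j(u))$ are rough. The rational point $\pi_0(u)=c$ lifts. Applying Step 3 repeatedly, so does $\pi_n(u)=u$.
\end{proof}

\subsection{The Base Case}
We now treat a set of codimension two that lies in a hyperplane.
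\begin{proposition}\label{prop:hyperplane}
For every non-zero polynomial $F$ on $\A^n$, the complement of $\{F=y=0\}$ in $\A^n\times\A^1$ is parametrisable.
\end{proposition}
\begin{proof}
We may assume that $F$ is non-constant and squarefree. After a linear change of coordinates and a scaling, $F=F(b,x)$ is monic of degree $d$ in the last variable $x$. Let $(b,x,y)$ be an $R$-point of the complement. By Lemma \ref{lem:move}, we may assume that the discriminant of $F(b,T)$ is rough.

\textit{Step 1. A family of spinors.} Put $m=d+3$, and define $r_0=y$, $r_1=T-x$ and $r_{j+1}=Tr_j+r_{j-1}$. For $j\geq1$ the polynomial $r_j$ is monic of degree $j$. The spinor $(r_m,r_{m-1})$ generates the ideal $(T-x,y)$ of $R[T]$, so it is unimodular modulo $F(b,T)$. Lift $b$ to $A$ arbitrarily. By Theorem \ref{thm:spinor}, this spinor lifts modulo $F$ to a unimodular spinor $(f_0,g_0)$, with entries in $A[T]$ of degree less than $d$.

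These data, and a relation expressing unimodularity, involve finitely many variables of $A$. Adjoin six more, the coefficients of a monic cubic $p(T)$ and of a polynomial $q(T)$ of degree at most two. Write $t$ for all these variables, and put
\[\psi=(f,g)=(f_0+Fp,\ g_0+Fq).\]
Then $f$ is monic of degree $m$, $\deg g<m$, and $f,g,F$ generate the unit ideal of $\Q[t][T]$. There is an $R$-point $t_0$ at which the lift of $b$ takes the value $b$ and $\psi$ takes the value $(r_m,r_{m-1})$.

For $j=2,3$, we claim that
\begin{equation}\label{eq:codim}
\{t:\deg\gcd(f,g)\geq j\}\ \text{ has codimension exactly }j.
\end{equation}
Fix all variables but the last six, over an algebraically closed field. A common divisor of $f$ and $g$ is prime to $F$. For a monic polynomial of degree $j$ prime to $F$, dividing both $f$ and $g$ imposes $2j$ independent affine conditions on $(p,q)$. Each $f$ has finitely many monic divisors, so the locus has dimension $j+6-2j$ in $\A^6$, as claimed.

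\textit{Step 2. Two brackets.} We write the subresultants\footnote{See, for example, \cite{BPR}. The facts we need are proved here.} of $f$ and $g$ as brackets with $\psi$. Let $h_i$ be the remainder of $T^ig$ modulo $f$. For $j=1,2$, form the square matrix whose $i$th row, for $0\leq i\leq m-1-j$, consists of the coefficients of $T^{m-1},\dots,T^{j+1}$ in $h_i$, followed by $h_i$ itself. Its determinant $\lambda_j$ has degree at most $j$, by column operations. Let $\xi_j$ be the determinant obtained on replacing the last entry of each row by $T^i$. Then $\lambda_j\equiv\xi_jg\pmod f$, so
\[\lambda_j=\{\kappa_j,\psi\},\qquad\kappa_j=(\xi_j,\eta_j),\qquad\deg\xi_j\leq m-1-j,\quad\deg\eta_j\leq m-2-j.\]

The coefficient of $T^2$ in $\lambda_2$ and the coefficient of $T^{m-2}$ in $\xi_1$ are the same minor $s\in\Q[t]$. The first component of \eqref{eq:ptolemy} reads $\{\kappa_2,\kappa_1\}f=\lambda_2\xi_1-\lambda_1\xi_2$. The right side has degree at most $m$, and its coefficient of $T^m$ is $s^2$. Hence
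\begin{equation}\label{eq:bracket}
\{\kappa_2,\kappa_1\}=s^2.
\end{equation}

Let $\mu\in\Q[t]$ be the product of $s$ and the resultant of $F$ and $\lambda_2$. We claim that $\mu\neq0$ wherever $\gcd(f,g)$ has degree exactly two. If $s$ vanished there, some $\xi\ne0$ of degree at most $m-3$ would leave $\xi g$ with a remainder of degree at most one modulo $f$. This remainder is divisible by the gcd, and so is zero. Then $f/\gcd(f,g)$, of degree $m-2$, would divide $\xi$. So $s\neq0$, and $\lambda_2$ is a non-zero scalar multiple of the gcd, which is prime to $F$. This proves the claim. By \eqref{eq:codim} such points exist, so $\mu$ is not the zero polynomial.

\textit{Step 3. Translation.} Move $\psi$ in the direction of the parabolic translations fixing $\kappa_2$:
\[\psi_w=(f_w,g_w)=\psi-\mu\,(w_1+w_2T)\,\kappa_2.\]
Again $f_w$ is monic of degree $m$, and by \eqref{eq:bracket},
\[\{\kappa_2,\psi_w\}=\lambda_2,\qquad\{\kappa_1,\psi_w\}=\lambda_1+s^2\mu\,(w_1+w_2T).\]
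Where $\mu=0$, we have $\psi_w=\psi$. Where $\mu\neq0$, the spinors $\kappa_1,\kappa_2$ form a basis, so these two brackets generate the ideal $(f_w,g_w)$; moreover $\lambda_2$ has degree two and is prime to $F$. In either case $f_w,g_w,F$ have no common root.

Let $Z$ be the set of $(t,w)$ where $\deg\gcd(f_w,g_w)\geq2$. It is closed, being the locus where multiplication by $g_w$ modulo $f_w$ has corank at least two. Where $\mu\neq0$, it is given by
\[\lambda_1+s^2\mu\,(w_1+w_2T)=0.\]
Its part over $\mu=0$ lies in $\{\deg\gcd(f,g)\geq3\}$, which has codimension three. So Proposition \ref{prop:graph} applies, with $\nu=s^2\mu$ and with $v$ the pair of coefficients of $\lambda_1$.

\textit{Step 4. Recovering a point.} The point $(t_0,0)$ avoids $Z$, and therefore lifts to the complement of $Z$. We obtain a lift $\tilde b$ of $b$ and a lift $(\tilde f,\tilde g)$ of $(r_m,r_{m-1})$ to $A[T]$. The element $F(\tilde b,T)$ is a unit in the algebra $E=A[T]/(\tilde f,\tilde g)$.

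As an $A$-module, $E$ is the cokernel of an $m\times m$ matrix, and all its fibres have dimension at most one. By Nakayama's lemma it is generated by $1$. Comparing Fitting ideals gives $E=A/(\tilde y)$, where $\tilde y$ is the determinant of the matrix. Let $\tilde x\in A$ represent $T$. Then $F(\tilde b,\tilde x)$ and $\tilde y$ generate the unit ideal of $A$.

Finally, $E\otimes_AR=R[T]/(T-x,y)$. So the image of $\tilde y$ is a unit multiple of $y$, and the image of $\tilde x$ is congruent to $x$ modulo $y$. Scale $\tilde y$ by an element of $R^\times=\Q^\times$, and add a multiple of $\tilde y$ to $\tilde x$. Then $(\tilde b,\tilde x,\tilde y)$ lifts $(b,x,y)$.
\end{proof}

\subsection{The General Case}
\begin{theorem}[Purity]\label{thm:purity}
If $Z\subset\A^n$ is closed of codimension at least two, then $\A^n\setminus Z$ is parametrisable.
\end{theorem}
\begin{proof}
We use induction on $n$, the case $n\leq1$ being trivial. By Lemma \ref{lem:move} we may enlarge $Z$, so assume that it has pure codimension two. In general linear coordinates $(x,y)\in\A^{n-1}\times\A^1$, projection maps $Z$ birationally onto a reduced hypersurface $F(x)=0$. Hence $q(x)y=h(x)$ on $Z$, for some polynomials $h$ and $q$ with $q$ coprime to $F$. Enlarge $Z$ once more, to
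\[\{F=qy-h=0\}\cup\{F=q=0\}.\]

Let the $R$-point $(x,y)$ avoid $Z$. By Lemma \ref{lem:move} we may assume $F(x)\neq0$. By induction, $x=\varphi(t)$ for a morphism $\varphi:\A^N\to\A^{n-1}\setminus\{F=q=0\}$ and some $t\in R^N$. Then $F\circ\varphi\neq0$, and $q\circ\varphi$ has an inverse $q'$ modulo $F\circ\varphi$. The morphism
\[(t,y')\mapsto\big(\varphi(t),\ y'+q'(t)h(\varphi(t))\big)\]
pulls $Z$ back to $\{F\circ\varphi=y'=0\}$, and $(x,y)$ is the image of an $R$-point. Apply Proposition \ref{prop:hyperplane}.
\end{proof}

\begin{corollary}[Coprime Values]
Let $F_1,\dots,F_r\in\Z[x_1,\dots,x_n]$ have no non-constant common factor, and let $c$ be a non-zero integer. The integer solutions of $\sum z_iF_i(x)=c$ form a finite union of polynomial families.
\end{corollary}
\begin{proof}
Let $(x,z)$ be a solution in $R$. Theorem \ref{thm:purity} lifts $x$ to $\tilde x$ with $\sum a_iF_i(\tilde x)=1$ for some $a_i\in A$. Take any lifts $\tilde z_i$, and add $a_i\big(c-\sum_j\tilde z_jF_j(\tilde x)\big)$ to $\tilde z_i$. This lifts the solution, and Lemma \ref{lem:compact} applies.
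\end{proof}

\section{Products, Blow-Ups, and Euler's Equation}\label{sec:app}
Both applications use the following observation. Let $C$ be a $\Q$-algebra, let $K_j$ be number fields, and let $\beta_j\in C\otimes K_j$. If all the conjugates of all the $\beta_j$ are pairwise comaximal in $C\otimes\ol\Q$, then the natural map
\begin{equation}\label{eq:crt}
C\Big/\Big(\prod_jN\beta_j\Big)\longrightarrow\prod_j(C\otimes K_j)/(\beta_j)
\end{equation}
is an isomorphism. After tensoring with $\ol\Q$, this is the Chinese remainder theorem.

\subsection{Product Equations}
\begin{theorem}
For every $F\in\Z[x]$ and $r\geq1$, the integer solutions of $y_1\cdots y_r=F(x)$ form a finite union of polynomial families.
\end{theorem}
\begin{proof}
The case $F=0$ is trivial. Otherwise write $F=c\prod F_j^{e_j}$, with the $F_j$ distinct, monic and irreducible over $\Q$. By Lemma \ref{lem:compact}, it suffices to lift a solution in $R$. If $F(x)=0$, then $x$ is rational and some $y_i$ is zero, and the other $y_i$ may be lifted freely.

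Suppose $F(x)\neq0$. In a B\'ezout domain, any two factorisations of a non-zero element have a common refinement. So there are factorisations
\begin{equation}\label{eq:factor}
F_j(x)=u_{j0}u_{j1}\cdots u_{js}
\end{equation}
such that each $y_i$ is a rational multiple of a monomial in the $u_{jl}$, and the formal product of these monomials is $\prod_{j,l}u_{jl}^{e_j}$. It is enough to lift $x$ and the $u_{jl}$ subject to \eqref{eq:factor}.

Let $\theta_j$ be a root of $F_j$, and put $K_j=\Q(\theta_j)$. For $l\geq1$, let $\alpha_{jl}$ generate the ideal $(x-\theta_j,u_{jl})$ of $R_{K_j}$. Then $R_{K_j}/(\alpha_{jl})=R/(u_{jl})$, so $u_{jl}=c_{jl}N\alpha_{jl}$ with $c_{jl}\in\Q^\times$. Put $\beta_j=\prod_{l\geq1}\alpha_{jl}$. Locally at a prime containing $x-\theta_j$ we have $(x-\theta_j)=(F_j(x))$, as $F_j'(\theta_j)$ is a unit, and hence $(\alpha_{jl})=(u_{jl})$. At other primes the $\alpha_{jl}$ are units. Thus $\beta_j$ divides $x-\theta_j$. Since differences of distinct roots are units, the conjugates of the $\beta_j$ are pairwise comaximal.

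Choose $\Q$-bases of the $K_j$, and regard $(\alpha_{jl})$ as an $R$-point of an affine space. Over $\ol\Q$ the conjugates of the $\alpha_{jl}$ are coordinates on this space, and the conjugates of the $\beta_j$ are monomials in disjoint sets of coordinates. The locus where two of these monomials vanish is defined over $\Q$ and has codimension at least two. By Theorem \ref{thm:purity}, there are lifts $\tilde\alpha_{jl}\in A\otimes K_j$ for which the conjugates of the products $\tilde\beta_j$ are still pairwise comaximal.

By \eqref{eq:crt} for $A$, some $\tilde x\in A$ is congruent to $\theta_j$ modulo $\tilde\beta_j$ for all $j$. By \eqref{eq:crt} for $R$, we can add a multiple of $\prod N\tilde\beta_j$ so that $\tilde x$ lifts $x$. Taking norms, $N\tilde\beta_j$ divides $F_j(\tilde x)$. Put $\tilde u_{jl}=c_{jl}N\tilde\alpha_{jl}$ for $l\geq1$, and define $\tilde u_{j0}\in A$ by \eqref{eq:factor}. It lifts $u_{j0}$, since $R$ is a domain.
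\end{proof}

\subsection{Allowing Denominators}
For projective varieties, purity allows us to use certain rational functions in place of polynomials.
\begin{definition}
Let $\Lambda$ be the localisation of $A$ at all elements whose images in $R$ are units, and let $I$ be the kernel of $\Lambda\to R$.\defn
\end{definition}
\noindent The ring $\Lambda$ is a domain, and the prime ideal $I$ lies in its Jacobson radical. The extension of $I$ lies in the radical of every quotient of $\Lambda$ and of every integral extension of such a quotient. In these rings, elements generate the unit ideal if they do so modulo $I$. Likewise a line bundle is trivial if it is trivial modulo $I$.

\begin{lemma}\label{lem:denominators}
If $X$ is projective, every point of $X(R)$ that comes from $X(\Lambda)$ lifts.
\end{lemma}
\begin{proof}
Such a point is $\varphi(t)$, where $\varphi$ is a morphism to $X$ from an open set $\{h\neq0\}\subset\A^N$, and $h(t)$ is a unit. As $X$ is projective, $\varphi$ extends to an open set $U$ whose complement has codimension at least two. The point $t\in U(R)$ lifts, by Theorem \ref{thm:purity}.
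\end{proof}

\subsection{Blowing Up}
To pass through a sequence of blow-ups, we lift from thickenings of $R$ as well as from $R$.
\begin{proposition}\label{prop:blowup}
Let $X\to\PP^2$ be a composite of blow-ups at closed points, and let $e\in\Lambda\setminus I$. Let $x\in X(\Lambda/eI)$, and suppose that its image in $X(\Frac R)$ lies on no exceptional curve. Then $x$ comes from $X(\Lambda)$.
\end{proposition}
\begin{proof}
Put $C=\Lambda/eI$. Every line bundle on $C\otimes K$ is trivial, for any number field $K$, since $R_K$ is a B\'ezout domain. In particular, a point of $\PP^2(C)$ is given by a unimodular triple, and any lift of this triple to $\Lambda$ is unimodular.

For the inductive step, let $X\to X_0$ be the blow-up at a closed point $p$ with residue field $K$, and assume the result for $X_0$ and all $e$. Let $E\cong\PP^1_K$ be the exceptional curve. Let $V\to X$ be the bundle of generators of the ideal sheaf of $E$. The inclusion of this ideal in $\OO_X$ defines a function $\varepsilon:V\to\A^1$. It is a smooth morphism, because $E$ is smooth. The conormal bundle of $E$ has degree one, so
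\[\varepsilon^{-1}(0)\cong\A^2_K\setminus\{0\},\]
the space of unimodular spinors over $K$.

Let $E_0\subset X_K$ be the exceptional curve over the tautological $K$-point above $p$. It maps isomorphically to $E$, and its conjugates are disjoint with sum $E$. The pullback of $\OO(-E_0)$ to $C\otimes K$ has a generator, with image $\delta\in C\otimes K$, say. The norm of this generator is a point $v\in V(C)$ above $x$ with $\varepsilon(v)=N\delta$.

Lift $\delta$ to $\tilde\delta\in\Lambda\otimes K$, and put $d=N\tilde\delta$. The hypothesis on $x$ gives $d\notin I$. The conjugates of $\delta$ are pairwise comaximal, and hence so are those of $\tilde\delta$. By \eqref{eq:crt}, the ring $\Lambda/(d)\cong(\Lambda\otimes K)/(\tilde\delta)$ is a $K$-algebra. The resulting $K$-structure on its quotient $C/(d)$ is the one induced by $x:\Spec C/(d)\to E$. The reduction of $v$ modulo $d$ is therefore a unimodular spinor over the $K$-algebra $C/(d)$. Lift its entries to obtain a point of $\varepsilon^{-1}(0)$ over $\Lambda/(d)$.

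This point and $v$ agree over $C/(d)$, so they glue to a point of $V$ over $\Lambda/(eI\cap(d))$ at which $\varepsilon=d$. We have
\[(eI\cap(d))^2\subset deI\subset eI\cap(d).\]
By smoothness of $\varepsilon$, the glued point extends to $\Lambda/deI$, still with $\varepsilon=d$. Let $x'\in X(\Lambda/deI)$ be its image. It extends $x$, and it pulls the ideal of $p$ back to $(d)$.

By induction, the image of $x'$ in $X_0$ comes from some $\tilde x_0\in X_0(\Lambda)$. The pullback $\mathfrak b$ of the ideal of $p$ along $\tilde x_0$ satisfies $\mathfrak b+deI=(d)$. As $I$ lies in the radical, $\mathfrak b=(d)$. By the universal property of the blow-up, $\tilde x_0$ comes from a point $\tilde x\in X(\Lambda)$.

It remains to see that $\tilde x$ extends $x$. Over $\Lambda/deI$, the points $\tilde x$ and $x'$ have the same image in $X_0$. Near $p$, the blow-up is $\{t_1\eta=t_2\xi\}\subset X_0\times\PP^1$, where $t_1,t_2$ are local parameters. Locally our two points are thus given by spinors $\kappa$ and $\kappa'$ having zero bracket with $(t_1,t_2)$. They agree on the subscheme $\{\kappa,\kappa'\}=0$. By \eqref{eq:ptolemy}, this bracket is annihilated by $t_1$ and $t_2$, and hence by $d$. The annihilator of $d$ in $\Lambda/deI$ is $eI/deI$. So the two points agree over $C$.
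\end{proof}

\subsection{Rational Surfaces}
\begin{theorem}
Let $X\subset\PP^n$ be a smooth projective surface which is birational to $\PP^2$ over $\Q$. Then $X$ is parametrisable. The integer solutions of its homogeneous equations form a finite union of polynomial families, and so do the primitive integer solutions.
\end{theorem}
\begin{proof}
By the factorisation theorem for birational maps of surfaces over a perfect field \cite[\S21]{Ma}, there is a surface $X'$ with morphisms to $X$ and to $\PP^2$, each a composite of blow-ups at closed points. The fibres of such a blow-up are points and projective lines, so $X'(\Frac R)\to X(\Frac R)$ is surjective. As $R$ is a B\'ezout domain, a projective variety has the same points over $R$ as over $\Frac R$. It therefore suffices to lift a point of $X'(R)$.

If the point lies on no exceptional curve of $X'\to\PP^2$, apply Proposition \ref{prop:blowup} with $e=1$, followed by Lemma \ref{lem:denominators}. Otherwise it lies on a curve isomorphic to $\PP^1_K$. Here $K=\Q$, since $\Q$ is algebraically closed in $\Frac R$. The point then comes from an $R$-point of $\A^2\setminus\{0\}$, which lifts by Theorem \ref{thm:purity}. So $X$ is parametrisable.

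The class of a sequence of primitive solutions is a unimodular vector in $R^{n+1}$, and defines a point of $X(R)$. A lift of this point is given by a unimodular vector in $A^{n+1}$, because $A$ is factorial. Since $R^\times=\Q^\times$, we may scale it to lift the original vector. Apply Lemma \ref{lem:compact} to the affine cone over $X$ with the origin removed. The primitive solutions are covered by finitely many maps $\varphi$ with integer coefficients, whose components have no common zero over $\ol\Q$.

The maps $(a,t)\mapsto a\varphi(t)$ give exactly the integer solutions. By the Nullstellensatz, the greatest common divisor of the components of $\varphi(t)$ divides a fixed non-zero integer. So the $t$ for which $\varphi(t)$ is primitive form a finite union of residue classes. Restricting to these classes gives exactly the primitive solutions.
\end{proof}

\begin{corollary}[Euler's Equation]
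The integer solutions of $x^3+y^3+z^3+w^3=0$ form a finite union of polynomial families, and so do the primitive integer solutions.
\end{corollary}
\begin{proof}
The surface is smooth. Euler's parametrisation is birational over $\Q$; an explicit inverse is given in \cite[Theorem 1]{GV}.
\end{proof}

\appendix
\section*{Notation}
\begin{center}\small
\begin{tabular}{ll}
\hline
\textbf{Rings}&\\
$\sZ$, $R$ & An ultrapower of $\Z$, and $\sZ\otimes\Q$\\
$\omega$ & The class of the sequence $(i!)$\\
$A$ & The polynomial ring over $\Q$ on the elements of $R$\\
$\ol a$, $\tilde a$ & The image in $R$ of an element of $A$; a lift\\
$\Lambda$, $I$ & The localisation of $A$ in Section \ref{sec:app}, and the kernel of $\Lambda\to R$\\
$N$ & The norm of a finite free algebra (also a dimension)\\
\hline
\textbf{Spinors}&\\
$\kappa=(\xi,\eta)$, $\psi$ & Two-component spinors\\
$\{\cdot,\cdot\}$, $P^\kappa_v$ & The bracket, and the parabolic translations fixing $\kappa$\\
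$\kappa\sim\kappa'$ & Both spinors lift, or neither does\\
$\lambda_1,\lambda_2$ & Subresultants, written as brackets\\
\hline
\end{tabular}
\end{center}

\end{document}
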